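\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A short proof of the H\"older continuity of tangent cones\\
under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colding and Naber proved that, under a lower Ricci curvature bound, small balls
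centered along the interior of a minimizing geodesic vary H\"older continuously
in the Gromov--Hausdorff distance. We give a short proof. The idea is to run the
heat flow of $M\times M$ on the distance function and to differentiate the
result along a pair of almost minimizing curves. The Bakry--\'Emery estimate
controls this derivative for every such pair, so there is no exceptional set and
the geodesic itself may be one of the two curves. This removes the induction
that is the main difficulty in the earlier proofs. The argument gives the
exponent $1/(n+2)$, and it applies directly to every minimizing geodesic in a
limit space.
\end{abstract}

\section{Introduction}

We first state the theorem, for manifolds, for their limits and for tangent
cones. We then recall how it has been proven before and explain what is done
differently here.

\subsection{H\"older continuity of small balls and of tangent cones}

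Let $M$ be a complete connected Riemannian manifold of dimension $n\geq 2$ with
\begin{equation}\label{e:ric}
\Ric_M\geq -(n-1)\, .
\end{equation}
Let $\gamma:[0,\ell]\to M$ be a unit speed minimizing geodesic, let $\delta>0$,
and put $L=\min\{\delta\ell,1\}$.

\begin{theorem}\label{t:main}
There is a constant $C(n)$ such that, whenever $0<r<L/10$ and
$\delta\ell<s<t<\ell-\delta\ell$,
\begin{equation}\label{e:main}
d_{GH}\big(B_r(\gamma(s)),B_r(\gamma(t))\big)\leq
C(n)\,r\left(\frac{t-s}{L}\right)^{\frac{1}{n+2}}.
\end{equation}
\end{theorem}

If $\delta\ell\leq 1$, then $L^{-1/(n+2)}\leq(\delta\ell)^{-1}$. So we obtain
theorem 1.1 of Colding--Naber \cite{CN} with $r_0=1/10$ and
$\alpha(n)=1/(n+2)$; the argument in \cite{CN} gives $\alpha(n)=1/(4n+2)$. As in
\cite{CN}, the exponent becomes $\frac12$ once a set of small measure is
discarded; see Proposition \ref{p:half}.

\begin{remark}
The statement in \cite{CN} is printed with no restriction on $\delta\ell$,
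although it is proven for geodesics of length at most one. A truncation, as in
theorem 1.1 of \cite{D}, is necessary. Indeed, the metric
$dx^2+(2+\sin x)^2d\phi^2$ on $\RR\times S^1$ has curvature at least $-1$, its
$x$-curves are lines, and small balls centered at $x=\pi/2$ and $x=-\pi/2$ are
not isometric. Hence no bound can tend to zero as $\delta\ell\to\infty$ with $r$
and $t-s$ fixed.
\end{remark}

Now let $M_\infty$ be a pointed Gromov--Hausdorff limit, collapsed or not, of
$n$-manifolds $M_i$ satisfying \eqref{e:ric}. The next two results were proven
in \cite{CN} for geodesics that are limits of geodesics in the $M_i$, and by
Deng \cite{D} for all geodesics, in both cases with some exponent $\alpha(n)$.

\begin{theorem}\label{t:limit}
The estimate \eqref{e:main} holds for every unit speed minimizing geodesic
$\gamma:[0,\ell]\to M_\infty$.
\end{theorem}

\begin{theorem}\label{t:cones}
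Let $\gamma$ be as in Theorem \ref{t:limit} and let
$\delta\ell<s<t<\ell-\delta\ell$. Suppose that, for one sequence $r_j\to0$, the
spaces $(M_\infty,r_j^{-1}d)$ based at $\gamma(s)$ and at $\gamma(t)$ converge
to $(Y_s,o_s)$ and $(Y_t,o_t)$. Then
\begin{equation}
d_{GH}\big(B_1(o_s),B_1(o_t)\big)\leq
C(n)\left(\frac{t-s}{L}\right)^{\frac{1}{n+2}}.
\end{equation}
\end{theorem}

\subsection{Earlier work}

The proof in \cite{CN} has two parts. The first is analytic. The distance to
$p=\gamma(0)$ is cut off and smoothed by the heat equation for a time of order
$r^2$, and the resulting function $h$ is shown to satisfy
\begin{equation}\label{e:CNhess}
\int_{\delta\ell}^{\ell-\delta\ell}\fint_{B_r(\gamma(u))}|\Hess h|^2\,du\leq C\, .
\end{equation}
In the second part one ball is moved to the other along geodesics to $p$, and
the distortion is estimated from \eqref{e:CNhess} by the segment inequality of
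Cheeger--Colding \cite{ChC}. This controls the distance between \emph{most}
pairs of trajectories, for as long as they stay near $\gamma$. It says nothing
about the single trajectory $\gamma$, so the whole ball could drift away from
$\gamma$, out of the region where \eqref{e:CNhess} is of use. Colding and Naber
exclude this by an induction on the radius, which starts from a Jacobi field
estimate at an infinitesimal scale and runs inside a continuity argument for the
volume ratios of the balls.

Deng \cite{D} extended the theorem to $\mathrm{RCD}(K,N)$ spaces. He replaces
the induction on the radius by an induction in time, using broken geodesics of
small excess. This produces one good geodesic between any two points, and a
non-branching theorem then gives the result for all geodesics. Refinements and
adaptations of the scheme of \cite{CN} can be found in \cite{KL}, \cite{HLW} and
\cite{LW}.

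Several of our ingredients come from earlier work. The use of the heat flow, and
the estimates of Section \ref{ss:hess}, are due to Colding and Naber; we prove
the versions that we need from scratch and without cutoff functions. Combining
the first variation formula with the segment inequality goes back to \cite{ChC}.
Lemma \ref{l:commute} is a quantitative form of an argument in Gigli's proof of
the splitting theorem \cite{G}, where the Bakry--\'Emery estimate is applied to
perturbations of a Busemann function $b$ to show that the heat flow commutes
with differentiation along $\nabla b$. Replacing points by heat kernel measures
is familiar from \cite{GM} and \cite{Ba}, and Bru\`e--Semola \cite{BS} study
flows by differentiating a substitute for the distance, in their case the Green
function. What is new here, as far as we know, is Proposition \ref{p:parallel},
which holds for every pair of curves, and the resulting proof of the theorem.

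\subsection{Outline of the proof of Theorem \ref{t:main}}

Let $\eps$ be small, and let $D(x_1,x_2)$ be the average of $d(y_1,y_2)$ when
each $y_i$ is distributed according to the heat kernel at $x_i$ at time
$(\eps r)^2$. Then $|D-d|\leq C\eps r$ everywhere. We differentiate $D$, rather
than $d$, along two curves $\sigma_1,\sigma_2$ that almost minimize the distance
from $p$.

Along such a curve the smoothed distance $h$ grows at almost unit speed, so the
Bakry--\'Emery estimate is almost an equality there. It follows that the heat
kernel measure centered at $\sigma_i(u)$ moves almost as if it were carried by
$\nabla h$ (Lemma \ref{l:commute}). The error is measured on the curve
$\sigma_i$ itself. Up to this error, the derivative of $D(\sigma_1,\sigma_2)$ is
an \emph{average} of integrals of $\Hess h$ over segments, and averages are what
the segment inequality controls. The outcome is that, near $\gamma$ and for
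curves that fail to minimize by at most $C\eps^{-n}r^2$, the distance
$d(\sigma_1,\sigma_2)$ changes over $[s,t]$ by at most
\begin{equation}\label{e:outline}
C\,r\,\big(\eps+\eps^{-n/2}\sqrt{t-s}\big)\, .
\end{equation}

Taking $\sigma_1=\gamma$ shows at once that none of these curves drifts away
from $\gamma$. Their endpoints are $\eps r$-dense in both balls, by the same
excess estimate at either end, so we never need to compare the volumes of the
two balls. Matching the two endpoints of each curve gives the Gromov--Hausdorff
approximation, and $\eps=(t-s)^{1/(n+2)}$ balances the two terms in
\eqref{e:outline}.

Section \ref{s:heat} contains the heat flow estimates and Section \ref{s:GH} the
geometric argument. The only results quoted are the five classical facts in
Section \ref{ss:facts}.

\section{Heat flow estimates for distance functions}\label{s:heat}

From now on $k=n-1$, and $C$ denotes a constant that depends only on $n$ and may
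change from line to line. We write $d_p=d(p,\cdot)$ and
$V(x,r)=\Vol(B_r(x))$. The heat kernel is $H_\tau(x,y)$, and
$P_\tau f(x)=\int H_\tau(x,y)f(y)\,dy$. Almost every pair $y_1,y_2$ is joined by
a unique minimizing geodesic, and $\int_{[y_1,y_2]}F$ is the integral of $F$
over it with respect to arc length.

\subsection{Standard facts}\label{ss:facts}

\begin{enumerate}
\item[(F1)] \emph{Laplacian and volume comparison.} In the sense of
distributions $\Delta d_p\leq k(1+1/d_p)$. For $0<a\leq b$ we have
$V(x,b)\leq (b/a)^n e^{kb}\,V(x,a)$.

\item[(F2)] \emph{Gaussian bounds} (\cite{LY}; for this form see theorem 1.2 of
\cite{JLZ}). We have $P_\tau1=1$, and for $0<\tau\leq1$
\[
\frac{e^{-d(x,y)^2/3\tau}}{C\,V(x,\sqrt\tau)}\leq H_\tau(x,y)\leq
\frac{C\,e^{-d(x,y)^2/5\tau}}{V(x,\sqrt\tau)}\, .
\]
In particular, $P_\tau f$ is defined and smooth for every Lipschitz function
$f$.

\item[(F3)] \emph{The Bakry--\'Emery estimate} (\cite{BE}; section 3.2 of
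\cite{BGL}). On a complete manifold of any dimension with $\Ric\geq-k$, every
Lipschitz function $f$ satisfies
\[
|\nabla P_\tau f|\leq e^{k\tau}\big(P_\tau|\nabla f|^2\big)^{1/2}.
\]
(The usual statement, for $f\in C_c^\infty$, extends by cutting off and
smoothing.)

\item[(F4)] \emph{Minimality of the heat flow} (cf.\ chapter 8 of \cite{Gr}).
Let $U\geq0$ be locally Lipschitz and $F\geq0$ continuous on $M\times[a,b]$,
with $(\partial_\theta-\Delta)U\geq F$ in the sense of distributions. Then
\[
U_b\geq P_{b-a}U_a+\int_a^bP_{b-\theta}F_\theta\,d\theta\, .
\]
(With the Dirichlet heat kernel of a bounded smooth domain this is the maximum
principle. One then exhausts $M$ and uses monotone convergence.)

\item[(F5)] \emph{The segment inequality} (theorem 2.11 of \cite{ChC}). For open
sets $A_1,A_2\subset B_R(o)$ and continuous $F\geq0$,
\[
\int_{A_1\times A_2}\Big(\int_{[y_1,y_2]}F\Big)\,dy_1\,dy_2\leq
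C\,e^{kR}R\,\big(\Vol(A_1)+\Vol(A_2)\big)\int_{B_{2R}(o)}F\, .
\]
\end{enumerate}

\subsection{Excess and Hessian bounds}\label{ss:hess}

We start with an upper bound for the heat flow of a distance function.

\begin{lemma}\label{l:upper}
For $p,x\in M$ and $0<\theta\leq1$,
\begin{align}
P_\theta d_p(x)&\leq d_p(x)+2n\theta\qquad\text{if } d_p(x)\geq1\, ,
\label{e:far}\\
P_\theta d_x(x)&\leq(2n+1)\sqrt\theta\, .\label{e:near}
\end{align}
\end{lemma}

\begin{proof}
For $0<a\leq1$ let $\phi(z)=(a^2+z^2)/2a$ on $[0,a]$ and $\phi(z)=z$ on
$[a,\infty)$. Then $\phi(z)\geq z$, $0\leq\phi'(z)\leq\min\{1,z/a\}$ and
$\phi''\leq1/a$, so (F1) gives $\Delta\phi(d_p)\leq2n/a$ on all of $M$. By (F4)
with $U=\phi(d_p)+2n\theta/a$ and $F=0$,
\[
P_\theta d_p\leq P_\theta\phi(d_p)\leq\phi(d_p)+2n\theta/a\, .
\]
Take $a=1$ for \eqref{e:far}, and $a=\sqrt\theta$, $p=x$ for \eqref{e:near}.
\end{proof}

The first consequence is that points of small excess are dense (cf.\ theorem 2.8
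of \cite{CN}). The excess of $p,q\in M$ is the function
$e=d_p+d_q-d(p,q)\geq0$.

\begin{lemma}\label{l:excess}
There is $C_0(n)\geq1$ with the following property. If $0<r\leq1/3$ and $o\in M$
satisfies $d_p(o)\geq1$, $d_q(o)\geq1$ and $e(o)\leq r^2$, then
\begin{enumerate}
\item $\int_{B_{2r}(o)}e\leq C_0\,r^2\,V(o,r)$;
\item for all $x\in B_r(o)$ and $0<\eps\leq1$ there is $x'\in B_{\eps r}(x)$
with $e(x')\leq C_0\,\eps^{-n}r^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:far}, $P_{r^2}e(o)\leq(4n+1)r^2$, and the lower bound in (F2) gives
the first claim. The second follows, after enlarging $C_0$, because
$B_{\eps r}(x)\subset B_{2r}(o)$ and
$V(o,r)\leq V(x,2r)\leq C\eps^{-n}V(x,\eps r)$.
\end{proof}

Fix a point $p$ and an interval $I=[s,t]$ with $0<t-s\leq1$. We will work with
the following curves.

\begin{definition}
A piecewise smooth unit speed curve $\sigma:I\to M$ is \emph{$E$-straight} if
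$d(p,\sigma(s))\geq1$ and there is a point $q$ with $d(\sigma(t),q)\geq1$ and
\begin{equation}\label{e:straight}
d(p,\sigma(s))+(t-s)+d(\sigma(t),q)\leq d(p,q)+E\, .
\end{equation}
\end{definition}

The basic example is a broken geodesic. Let $x$ have distance at least $2$ from
$p$ and from $q$, and let $u\in I$. Follow minimizing geodesics from $p$ to $x$
and from $x$ to $q$ at unit speed, passing through $x$ at time $u$. The
restriction of this curve to $I$ will be called $\sigma_{x,u}$. For it the left
side of \eqref{e:straight} equals $d_p(x)+d_q(x)$, so
\begin{equation}\label{e:broken}
\sigma_{x,u}\ \text{is $e(x)$-straight and}\ \sigma_{x,u}(u)=x\, .
\end{equation}

For $0<\theta\leq1$ and a unit speed curve $\sigma$, set
\begin{equation}
h_\theta=e^{-k\theta}P_\theta d_p\, ,\qquad
w^\sigma_\theta(u)=1-\frac{d}{du}\,h_\theta(\sigma(u))\, .
\end{equation}
By (F3) we have $|\nabla h_\theta|\leq1$, and so $w^\sigma_\theta\geq0$.

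\begin{lemma}\label{l:w}
If $\sigma$ is $E$-straight, then $\int_Iw^\sigma_\theta\leq E+5n\theta$.
\end{lemma}

\begin{proof}
Since $d_p\geq d(p,q)-d_q$, two applications of \eqref{e:far} give
\[
P_\theta d_p(\sigma(t))-P_\theta d_p(\sigma(s))
\geq d(p,q)-d_q(\sigma(t))-d_p(\sigma(s))-4n\theta\geq(t-s)-E-4n\theta\, .
\]
Multiply by $e^{-k\theta}\in[1-k\theta,1]$ and use $t-s\leq1$ to get
$h_\theta(\sigma(t))-h_\theta(\sigma(s))\geq(t-s)-E-5n\theta$.
\end{proof}

The next lemma is our version of \eqref{e:CNhess}.

\begin{lemma}\label{l:hess}
Let $0<r\leq1/3$ and let $\gamma$ be $r^2$-straight. There is
$\theta\in(0,r^2)$ such that
\begin{equation}\label{e:G}
G(u)=P_{2r^2-\theta}\big(|\Hess h_\theta|^2\big)(\gamma(u))
\qquad\text{satisfies}\qquad\int_IG\leq11n\, .
\end{equation}
\end{lemma}

\begin{proof}
Since $\partial_\theta h_\theta=\Delta h_\theta-kh_\theta$, the Bochner formula
gives
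\[
(\partial_\theta-\Delta)\big(1-|\nabla h_\theta|^2\big)
=2|\Hess h_\theta|^2+2\Ric(\nabla h_\theta,\nabla h_\theta)+2k|\nabla h_\theta|^2
\geq2|\Hess h_\theta|^2.
\]
Apply (F4) on $[a,T]$ with $T=2r^2$, and let $a\to0$. At the point $\gamma(u)$
we have $|\nabla h_T|\geq|1-w^\gamma_T(u)|$, so
\[
2\int_0^TP_{T-\theta}\big(|\Hess h_\theta|^2\big)(\gamma(u))\,d\theta
\leq1-|\nabla h_T|^2(\gamma(u))\leq2\,w^\gamma_T(u)\, .
\]
By Lemma \ref{l:w}, $\int_Iw^\gamma_T\leq11nr^2$. Integrate over $u\in I$ and
choose a $\theta\in(0,r^2)$ for which the integral in $u$ is at most its mean.
\end{proof}

\subsection{Differentiating the heat flow in an almost extremal direction}

The following pointwise inequality is what lets us treat individual curves. It
says that if $v$ almost realizes equality in (F3) for one function $g$, then
moving the center of the heat kernel in the direction $v$ acts on every
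Lipschitz function almost like the vector field $\nabla g$.

\begin{lemma}\label{l:commute}
Let $N$ be a complete manifold with $\Ric\geq-k$, let $f$ and $g$ be
$1$-Lipschitz functions on $N$, and let $v\in T_xN$ be a unit vector. Then
\begin{equation}
\Big|e^{-k\tau}\langle\nabla P_\tau f,v\rangle
-P_\tau\langle\nabla f,\nabla g\rangle(x)\Big|^2
\leq2\Big(1-e^{-k\tau}\langle\nabla P_\tau g,v\rangle\Big)\, .
\end{equation}
\end{lemma}

\begin{proof}
For $\lambda\in\RR$, apply (F3) to $g+\lambda f$ and use
$\sqrt z\leq(1+z)/2$:
\[
e^{-k\tau}\langle\nabla P_\tau(g+\lambda f),v\rangle
\leq\frac{1+P_\tau|\nabla g+\lambda\nabla f|^2(x)}{2}
\leq1+\lambda\,P_\tau\langle\nabla f,\nabla g\rangle(x)+\frac{\lambda^2}{2}\, .
\]
Now take $\lambda=e^{-k\tau}\langle\nabla P_\tau f,v\rangle
-P_\tau\langle\nabla f,\nabla g\rangle(x)$.
\end{proof}

\section{Gromov--Hausdorff approximations}\label{s:GH}

Throughout this section $0<r\leq1/3$ and $0<\eps\leq1/4$. We put $\rho=\eps r$
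and let $\mu_x$ be the probability measure $H_{\rho^2}(x,y)\,dy$.

\subsection{The segment inequality for heat kernel measures}

We need (F5) with the sets $A_i$ replaced by the measures $\mu_{x_i}$. This is a
matter of summing over balls of increasing radius.

\begin{lemma}\label{l:segment}
If $d(x_i,o)\leq3r$ for $i=1,2$, and $r^2\leq T\leq2r^2$, then for every
continuous $F\geq0$
\begin{equation}\label{e:gauss}
\iint\Big(\int_{[y_1,y_2]}F\Big)^2d\mu_{x_1}(y_1)\,d\mu_{x_2}(y_2)
\leq C\,\eps^{-n}\,r^2\,P_T(F^2)(o)\, .
\end{equation}
\end{lemma}

\begin{proof}
Put $V_i=V(x_i,\rho)$. For integers $j\geq1$ let
$Q_j=B_{j\rho}(x_1)\times B_{j\rho}(x_2)$ and $R_j=(3+j/4)\,r$, and let
$Q_0=\emptyset$. Both factors of $Q_j$ lie in $B_{R_j}(o)$. By (F2), the density
of $\mu_{x_1}\times\mu_{x_2}$ on $Q_j\setminus Q_{j-1}$ is at most
$Ce^{-(j-1)^2/5}/(V_1V_2)$. The Cauchy--Schwarz inequality, (F5) and the bound
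$V(x_i,j\rho)\leq e^{Cj}V_i$ give
\[
\int_{Q_j}\Big(\int_{[y_1,y_2]}F\Big)^2
\leq2R_j\int_{Q_j}\int_{[y_1,y_2]}F^2
\leq e^{Cj}\,r^2\,(V_1+V_2)\int_{B_{2R_j}(o)}F^2\, .
\]
Since $(2R_j)^2/3T\leq12+2j+j^2/12$, the lower bound in (F2) gives
\[
\int_{B_{2R_j}(o)}F^2\leq e^{Cj+j^2/12}\,V(o,\sqrt T)\,P_T(F^2)(o)\, .
\]
Finally, $V(o,\sqrt T)\leq V(x_i,5r)\leq C\eps^{-n}V_i$ for $i=1,2$. So the left
side of \eqref{e:gauss} is at most
\[
C\,\eps^{-n}\,r^2\,P_T(F^2)(o)\sum_{j\geq1}e^{Cj+j^2/12-(j-1)^2/5}\, ,
\]
and the series converges.
\end{proof}

\subsection{Straight curves are almost parallel}

We come to the main estimate.

\begin{proposition}\label{p:parallel}
Let $\gamma$ be $r^2$-straight and let $\sigma_1,\sigma_2$ be $E$-straight.
Suppose that $d(\sigma_i(u),\gamma(u))\leq3r$ for $i=1,2$ and all $u$ in an
interval $J\subset I$. Then for $u,u'\in J$
\begin{equation}\label{e:parallel}
\big|d(\sigma_1(u),\sigma_2(u))-d(\sigma_1(u'),\sigma_2(u'))\big|
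\leq C\Big(\eps r+\big(\sqrt E+\eps^{-n/2}r\big)\sqrt{t-s}\Big)\, .
\end{equation}
\end{proposition}

\begin{proof}
Let $\tau=\rho^2$ and define
\[
D(x_1,x_2)=\iint d(y_1,y_2)\,d\mu_{x_1}(y_1)\,d\mu_{x_2}(y_2)\, .
\]
By the triangle inequality and \eqref{e:near},
\begin{equation}\label{e:Dd}
|D-d|\leq2(2n+1)\,\eps r\, .
\end{equation}
The product $N=M\times M$ has $\Ric\geq-k$, and $D$ is the heat flow on $N$ of
the function $d$ at time $\tau$. Take $\theta$ and $G$ from Lemma \ref{l:hess},
and apply Lemma \ref{l:commute} on $N$ at the point $(\sigma_1(u),\sigma_2(u))$,
with
\[
f=\frac{d(y_1,y_2)}{\sqrt2}\, ,\qquad
g=\frac{h_\theta(y_1)+h_\theta(y_2)}{\sqrt2}\, ,\qquad
v=\frac{(\sigma_1'(u),\sigma_2'(u))}{\sqrt2}\, .
\]
Both $f$ and $g$ are $1$-Lipschitz. Writing $w_i=w^{\sigma_i}_{\theta+\tau}$ and
using $e^{-k\tau}P_\tau h_\theta=h_{\theta+\tau}$, we have
\[
\langle\nabla P_\tau f,v\rangle=\frac12\,\frac{d}{du}D(\sigma_1,\sigma_2)\, ,
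\qquad
e^{-k\tau}\langle\nabla P_\tau g,v\rangle=1-\frac{w_1+w_2}{2}\, .
\]
For almost every $(y_1,y_2)$ the gradient of $d$ is $(-c'(0),c'(l))$, where
$c:[0,l]\to M$ is the unit speed minimizing geodesic from $y_1$ to $y_2$. Hence
\begin{equation}\label{e:firstvar}
2\langle\nabla f,\nabla g\rangle
=\langle\nabla h_\theta,c'(l)\rangle-\langle\nabla h_\theta,c'(0)\rangle
=\int_0^l\Hess h_\theta(c',c')\, .
\end{equation}
Therefore, for almost every $u\in J$, Lemma \ref{l:commute} gives
\begin{align*}
e^{-k\tau}\Big|\frac{d}{du}D(\sigma_1,\sigma_2)\Big|
&\leq2\sqrt{w_1+w_2}
+\iint\Big(\int_{[y_1,y_2]}|\Hess h_\theta|\Big)\,
d\mu_{\sigma_1(u)}\,d\mu_{\sigma_2(u)}\\
&\leq2\sqrt{w_1+w_2}+C\,\eps^{-n/2}\,r\,\sqrt{G}\, .
\end{align*}
In the second line we used the Cauchy--Schwarz inequality and Lemma
\ref{l:segment}, with $o=\gamma(u)$ and $T=2r^2-\theta$. By Lemma \ref{l:w} we
have $\int_I(w_1+w_2)\leq2E+20nr^2$, and by Lemma \ref{l:hess} we have
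$\int_IG\leq11n$. Using the Cauchy--Schwarz inequality once more,
\[
\int_J\Big|\frac{d}{du}D(\sigma_1,\sigma_2)\Big|\,du
\leq C\big(\sqrt E+\eps^{-n/2}r\big)\sqrt{t-s}\, .
\]
Together with \eqref{e:Dd} this proves \eqref{e:parallel}.
\end{proof}

Since $\gamma$ may be one of the two curves, the assumption that they stay near
$\gamma$ needs to be checked at one time only.

\begin{corollary}\label{c:stay}
There is $c_0(n)\in(0,1)$ with the following property. Let $\gamma$ be
$r^2$-straight and let $\sigma$ be $E$-straight, where $E\geq r^2$ and
$E\,(t-s)\leq c_0\,r^2$. If $d(\sigma(u_0),\gamma(u_0))\leq2r$ for one
$u_0\in I$, then $d(\sigma(u),\gamma(u))<3r$ for all $u\in I$.
\end{corollary}

\begin{proof}
The right side of \eqref{e:parallel} is at most
$C(\eps+2\eps^{-n/2}\sqrt{c_0})\,r$. Choose first $\eps$ and then $c_0$,
depending only on $n$, so that this is less than $r$. Let $J$ be the component
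of $u_0$ in the closed set $\{u\in I:d(\sigma(u),\gamma(u))\leq3r\}$. By
Proposition \ref{p:parallel} with $\sigma_1=\gamma$ and $\sigma_2=\sigma$, we
have $d(\sigma,\gamma)<3r$ on $J$. So $J$ is also open in $I$, and $J=I$.
\end{proof}

\subsection{Proof of Theorems \ref{t:main}, \ref{t:limit} and \ref{t:cones}}

All three theorems follow from the next statement, in which $\gamma$ is only
required to be almost minimizing.

\begin{theorem}\label{t:normalized}
Let $\gamma:I\to M$ be $r^2$-straight, with $q$ as in \eqref{e:straight}.
Suppose that $\gamma(s)$ and $\gamma(t)$ have distance at least $3$ from both
$p$ and $q$. Then
\begin{equation}
d_{GH}\big(B_r(\gamma(s)),B_r(\gamma(t))\big)\leq C\,r\,(t-s)^{\frac1{n+2}}\, .
\end{equation}
\end{theorem}

\begin{proof}
Put $\eps=(t-s)^{1/(n+2)}$ and $E=C_0\,\eps^{-n}r^2$, so that
$E\,(t-s)=C_0\,\eps^2r^2$. Two balls of radius $r$ are always at
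Gromov--Hausdorff distance at most $r$. We may therefore assume that
$\eps\leq1/4$ and $C_0\,\eps^2\leq c_0$.

Let $\Sigma$ be the set of $E$-straight curves $\sigma$ with
$d(\sigma(u),\gamma(u))\leq2r$ for some $u\in I$. It contains $\gamma$. By
Corollary \ref{c:stay}, Proposition \ref{p:parallel} applies with $J=I$ to any
$\sigma_1,\sigma_2\in\Sigma$. As $\eps^{-n/2}\sqrt{t-s}=\eps$, it gives a
constant $C_1(n)$ such that
\begin{equation}\label{e:distortion}
\big|d(\sigma_1(s),\sigma_2(s))-d(\sigma_1(t),\sigma_2(t))\big|
\leq C_1\,\eps r\, .
\end{equation}
Let $C_2=C_1+1$. Say that $x\in B_r(\gamma(s))$ and $y\in B_r(\gamma(t))$ are
related if some $\sigma\in\Sigma$ satisfies
\[
d(x,\sigma(s))\leq C_2\,\eps r\qquad\text{and}\qquad
d(y,\sigma(t))\leq C_2\,\eps r\, .
\]
By \eqref{e:distortion}, this relation distorts distances by at most
$(C_1+4C_2)\,\eps r$. It remains to see that every point of either ball is
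related to a point of the other.

Let $x\in B_r(\gamma(s))$. By \eqref{e:straight} we have
$e(\gamma(s))\leq r^2$, so Lemma \ref{l:excess} gives a point
$x'\in B_{\eps r}(x)$ with $e(x')\leq E$. This point lies in
$B_{2r}(\gamma(s))$ and so has distance at least $2$ from $p$ and $q$. By
\eqref{e:broken}, the curve $\sigma=\sigma_{x',s}$ belongs to $\Sigma$. Applying
\eqref{e:distortion} to $\sigma$ and $\gamma$ gives
$d(\sigma(t),\gamma(t))<r+C_2\,\eps r$. Hence a minimizing geodesic from
$\sigma(t)$ to $\gamma(t)$ contains a point $y\in B_r(\gamma(t))$ with
$d(y,\sigma(t))\leq C_2\,\eps r$, and $x$ is related to $y$. For a point of
$B_r(\gamma(t))$ the argument is the same with $s$ and $t$ interchanged.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main}, \ref{t:limit} and \ref{t:cones}]
Multiply all distances by $3/L$. This preserves \eqref{e:ric}. Afterwards
$r<1/3$, the points $\gamma(s)$ and $\gamma(t)$ have distance more than $3$ from
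the endpoints $p$ and $q$ of $\gamma$, and we must show that
$d_{GH}\leq Cr\,(t-s)^{1/(n+2)}$. This is trivial if $t-s\geq1$, so assume
$t-s<1$. On a manifold $\gamma|_{[s,t]}$ is $0$-straight, and Theorem
\ref{t:normalized} gives Theorem \ref{t:main}.

In a limit space, choose $p_i,x_i,y_i,q_i\in M_i$ converging to
$p,\gamma(s),\gamma(t),q$. Then $d(x_i,y_i)\to t-s$ and
\[
d(p_i,x_i)+d(x_i,y_i)+d(y_i,q_i)-d(p_i,q_i)\to0\, .
\]
So for large $i$ a minimizing geodesic from $x_i$ to $y_i$ satisfies the
hypotheses of Theorem \ref{t:normalized}, with respect to $p_i$ and $q_i$.
Letting $i\to\infty$ gives Theorem \ref{t:limit}. Theorem \ref{t:cones} follows
by taking $r=r_j$ in Theorem \ref{t:limit}, dividing by $r_j$ and letting
$j\to\infty$.
\end{proof}

\subsection{The exponent $\frac12$ on sets of large measure}

The proofs of the theorems are now complete. Colding and Naber also observe that
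their approximation is $\frac12$-H\"older in $t-s$ away from a set of small
measure, and show by example that $\frac12$ cannot be improved. We end by
recovering this estimate. Once Corollary \ref{c:stay} is known, their
computation can be carried out directly.

Let $\gamma$ be a minimizing geodesic from $p$ to $q$, normalized as above so
that $\gamma(I)$ has distance at least $3$ from $p$ and $q$. Put
$B=B_r(\gamma(t))$. For $x\in B$ write $\sigma_x=\sigma_{x,t}$ and
$\psi(x)=\sigma_x(s)$, so that $\psi$ moves $x$ a distance $t-s$ toward $p$.

\begin{proposition}\label{p:half}
If $0<\eta\leq1/2$ and $t-s\leq c_0\,\eta/C_0$, then there is a set $A\subset B$
with $\Vol(A)\geq(1-\eta)\Vol(B)$ and
\begin{equation}
\fint_{A\times A}\big|d(\psi(x),\psi(y))-d(x,y)\big|\,dx\,dy
\leq C\,\eta^{-1/2}\,r\,\sqrt{t-s}\, .
\end{equation}
\end{proposition}

\begin{proof}
Let $E=C_0\,r^2/\eta$, let $A_u=\{x\in B_r(\gamma(u)):e(x)\leq E\}$ for
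$u\in I$, and let $A=A_t$. By Lemma \ref{l:excess},
$\Vol(A_u)\geq(1-\eta)V(\gamma(u),r)$. By Corollary \ref{c:stay}, the curves
$\sigma_{x,u}$ with $x\in A_u$ stay within $3r$ of $\gamma$.

Sliding points a fixed distance at most $1$ toward $p$ or $q$ is injective off
the cut locus. By (F1) its Jacobian is at least $e^{-2k}$, provided the points
remain at distance at least $1$ from $p$ or $q$, respectively. Sliding $A_u$
toward $q$, into $B_{3r}(\gamma(t))$, shows that $V(\gamma(u),r)\leq C\Vol(B)$.
Sliding $A$ toward $p$ shows that $x\mapsto\sigma_x(u)$ pushes the volume on $A$
forward to a measure on $B_{3r}(\gamma(u))$ with density at most $C$.

Take $\theta$ and $G$ from Lemma \ref{l:hess}. For almost every
$(x,y,u)\in A\times A\times I$, the first variation formula and
\eqref{e:firstvar} give
\[
\Big|\frac{d}{du}d(\sigma_x,\sigma_y)\Big|
\leq|\sigma_x'-\nabla h_\theta|+|\sigma_y'-\nabla h_\theta|
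+\int_{[\sigma_x(u),\sigma_y(u)]}|\Hess h_\theta|\, .
\]
Since $|\sigma_x'-\nabla h_\theta|^2\leq2w^{\sigma_x}_\theta$, Lemma \ref{l:w}
bounds the integral over $I$ of the first two terms by $C\sqrt{E\,(t-s)}$. By
the previous paragraph, (F5) and (F2), the average of the last term over
$A\times A$ is at most
\[
C\,r\fint_{B_{6r}(\gamma(u))}|\Hess h_\theta|\leq C\,r\,\sqrt{G(u)}\, .
\]
By \eqref{e:G}, the integral of this over $I$ is at most $Cr\sqrt{t-s}$.
\end{proof}

\end{document}
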